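# The Penrose and Hawking–Penrose singularity theorems for Lipschitz metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the singularity theorems of Penrose and of Hawking–Penrose for locally Lipschitz Lorentzian metrics under distributional energy conditions. No non-branching hypothesis is needed: we prove that a distributional lower Ricci bound prevents maximizing causal curves from branching.

## 1. Introduction

### Previous results

Lipschitz metrics describe thin shells and impulsive gravitational waves. Whether the singularity theorems hold for them is a question going back to Hawking and Ellis [HE, §8.4]. The best previous results are the following.

- Penrose's theorem [P] holds for $C^{1,1}$ metrics [KSV] and for $C^1$ metrics (Graf [G]).
- The Hawking–Penrose theorem [HP] holds for $C^{1,1}$ metrics [GGKS]. For $C^1$ metrics it holds under the additional hypothesis that maximizing causal geodesics do not branch (Kunzinger–Ohanyan–Schinnerl–Steinbauer [KOSS]).
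- Hawking's theorem holds for Lipschitz metrics (Calisti–Graf–Hafemann–Kunzinger–Steinbauer [CGHKS]) and for certain Hölder metrics with $L^p$ curvature [KRSV]. The paper [CGHKS] leaves the other two theorems open and describes Hawking–Penrose as particularly difficult.
- Braun and Sálamo Candal [BS] develop timelike comparison theory for globally hyperbolic Lipschitz spacetimes. They conjecture that a lower timelike Ricci bound implies timelike non-branching.

Cavalletti, Manini and Mondino [CMM] prove a Penrose theorem for continuous metrics under a synthetic energy condition. To my knowledge, that condition has not been derived from the distributional one for Lipschitz metrics.

### Setting

Let $M$ be a connected smooth manifold of dimension $n=m+2\ge3$, with a time-oriented locally Lipschitz metric $g$ of signature $(-,+,\dots,+)$. Fix a complete smooth Riemannian metric $h$, and a smooth future timelike $h$-unit field $Z$ with flow $\Phi_s$.

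**Curvature.** In a chart, the covariant curvature tensor is
$$\mathrm{Rm}=\mathcal D(\partial g)+q(g,\partial g),\tag{1}$$
where $\mathcal D$ is a first-order operator with constant coefficients and $q$ is quadratic in $\partial g$. This distribution can be contracted with Lipschitz tensors. We consider the distributional inequality
$$\mathrm{Ric}(X,X)\ge-\kappa|X|_h^2.\tag{2}$$
The *null energy condition* (NEC) is (2) with $\kappa=0$ for all local Lipschitz null fields $X$, as in [KSV]. The *strong energy condition* (SEC) is (2) with $\kappa=0$ for all local smooth timelike fields.

**Geodesics.** Let $\mathcal K(x)$ be the intersection over $r>0$ of the closed convex hulls of the essential range of the Christoffel symbols on $B_r(x)$. It is a chart-independent compact convex set of connections at $x$. A *geodesic* is a Filippov solution, that is, a $C^{1,1}_{\rm loc}$ curve with
$$-\ddot\gamma\in\mathcal K(\gamma)(\dot\gamma,\dot\gamma)\quad\text{a.e.}$$
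For causal geodesics we also require $g(\dot\gamma,\dot\gamma)$ to be constant.

A *maximizer* is a causal curve whose segments all realize the time separation $\tau$. A *line* is a maximizer that is inextendible in both directions. An *incomplete ray* is a future- or past-directed maximizing causal geodesic $\gamma:[0,b)\to M$ with $b<\infty$ and no endpoint at $b$.

A null curve in a Lipschitz metric may have geodesic parametrizations that are not affinely related. Our incompleteness statements assert that one of them has finite range. There is no such ambiguity for timelike curves or for $C^1$ metrics.

**Trapped surfaces.** Let $S$ be a spacelike $C^2$ submanifold of codimension two, and let $\nu$ be a future null normal at $p\in S$. With $(e_A)$ a tangent frame orthonormal at $p$, put
$$\theta_S^+(\nu)=\max_{\nabla\in\mathcal K(p)}\Big(-\sum_A g(\nabla_{e_A}e_A,\nu)\Big).$$
For $C^1$ metrics this is the usual null expansion. We call $S$ *trapped* if $\theta_S^+(\nu)<0$ for all such $\nu$.

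**Genericity.** A regular $C^1$ causal curve $\gamma$ is *generic* if there are a point $p=\gamma(\lambda_0)$, a chart around $p$, a vector $V_0\perp\dot\gamma(\lambda_0)$, a sign and $c>0$ such that
$$\pm\mathrm{Rm}(V,X,X,V)\ge c\tag{3}$$
on a fixed neighbourhood of $p$, for all constant fields $(X,V)$ close to $(\dot\gamma(\lambda_0),V_0)$. This is modelled on [GGKS, KOSS]. For smooth metrics it is the classical condition.

### New results

**Theorem A (non-branching).**

(a) Suppose every point has a neighbourhood on which (2) holds, for some $\kappa$, for all Lipschitz null fields. Then two null maximizers, parametrized by $h$-arclength, that agree on a nondegenerate interval agree wherever both are defined.

(b) If the same holds for all smooth timelike fields, the conclusion holds for all maximizers.

**Theorem B (Penrose).** Suppose $(M,g)$ satisfies the NEC and has a noncompact Cauchy hypersurface. Let $S$ be a compact trapped surface without boundary, with $\theta_S^+\le-\theta_0<0$ on $h$-unit future null normals. Then there is a future-directed incomplete null ray $\gamma:[0,b)\to M$, normal to $S$, with $|\dot\gamma(0)|_h=1$ and $b\le(n-2)/\theta_0$.

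**Theorem C (Hawking–Penrose).** Suppose $(M,g)$ has no closed timelike curves, satisfies the SEC, and every line is generic. Suppose it contains one of the following:

1. a compact achronal topological hypersurface without boundary;
2. a compact trapped surface without boundary;
3. a point $p$ such that every future-inextendible null geodesic $\gamma$ from $p$ meets orthogonally some spacelike $C^2$ submanifold $S\subset J^+(p)$ of codimension two, with $\theta^+_S(\dot\gamma)<0$ there.

Then $(M,g)$ contains an incomplete ray.

Lines are geodesics, so it suffices that all inextendible causal geodesics be generic. Theorem A(b) proves the non-branching conjectured in [BS] for Lipschitz metrics, without global hyperbolicity. Theorem C is new even for $C^1$ metrics, since it has no non-branching hypothesis.

### Method

We use the strategy that Kunzinger, Steinbauer and Stojković [KSS] applied to the exponential map of a $C^{1,1}$ metric: mollify the metric, derive comparison estimates that are uniform in the mollification parameter, and pass to the limit.

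Here the uniform information is a lower bound on null Ricci curvature. In §3 it passes to the limit as an elliptic inequality for light cones. This inequality makes the direction field log-Lipschitz where a past and a future cone touch, which gives Theorem A. In §4 we use Theorem A and a null segment inequality to approximate a given null maximizer by smooth geodesics along which the curvature errors have small integral. Classical focusing then applies.

## 2. Preliminaries

Causal curves are locally Lipschitz and, unless called geodesics, are parametrized by $h$-arclength. We use the following known facts.

**(C1)** The relation $\ll$ is open, and push-up holds: $x\le y\ll z$ or $x\ll y\le z$ implies $x\ll z$. We have $x\ll y$ iff $\tau(x,y)>0$ iff a piecewise $C^1$ timelike curve joins $x$ to $y$. The function $\tau$ is lower semicontinuous [CG; KS, §5]. As usual, it follows that the sets $\partial I^\pm(A)$ are achronal topological hypersurfaces.

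**(C2)** Causal curves starting in a compact set subconverge locally uniformly to a causal curve or a point. The limit is inextendible if the $h$-lengths tend to infinity. The same holds for $g_k$-causal curves if $g_k\to g$ locally uniformly. The $g$-length of $g$-causal curves is upper semicontinuous under this convergence [CG, S].

**(C3)** Every maximizer can be parametrized as a causal geodesic with nowhere vanishing velocity. A $C^1$ limit of causal geodesics is a geodesic [LLS].

By (C1), the null maximizers are exactly the achronal causal curves.

On compact sets, geodesics satisfy $|\ddot\gamma|\le C|\dot\gamma|^2$. Hence $\log|\dot\gamma|_h$ is locally uniformly Lipschitz as a function of $h$-arclength. The Arzelà–Ascoli theorem, Fatou's lemma and (C3) give:

**(C4)** Suppose an exhausting sequence of segments of a maximizer is given geodesic parametrizations with unit $h$-speed at a fixed point. These subconverge to a geodesic parametrization of the whole curve. An upper bound on the parameter length on either side of that point passes to the limit.

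### Regularization

Call a sequence of functions on a relatively compact set *negligible* if it is uniformly bounded and tends to zero almost everywhere, hence in $L^1$. The next lemma is a null version of the curvature estimates of [CGHKS].

**Lemma 1.** Let $O$ be open and relatively compact, and suppose (2) holds near $\overline O$ for Lipschitz null fields. There are smooth Lorentzian metrics $g_k$ near $\overline O$ with these properties.

(a) They are uniformly Lipschitz and converge uniformly to $g$. If $x_k\to x$, every accumulation point of $\Gamma_k(x_k)$ lies in $\mathcal K(x)$.

(b) There is a negligible sequence of continuous functions $e_k\ge0$ such that $\mathrm{Ric}_k(w,w)\ge-(\kappa+e_k)|w|_h^2$ for all $g_k$-null vectors $w$.

(c) Given a compact coordinate ball $Q\subset O$, we can arrange that $g_k=g*\rho_{1/k}$ near $Q$, where $\rho\ge0$ is a standard mollifier. Then $\mathrm{Rm}_k-\mathrm{Rm}*\rho_{1/k}$ is negligible on $Q$.

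*Proof.* First work in one chart, with $\varepsilon=1/k$ and $g_\varepsilon=g*\rho_\varepsilon$. Then $g_\varepsilon-g=O(\varepsilon)$, $\partial g_\varepsilon-\partial g$ is negligible, and $\Gamma[g_\varepsilon]=\Gamma*\rho_\varepsilon+O(\varepsilon)$. By (1), $\mathrm{Rm}[g_\varepsilon]-\mathrm{Rm}*\rho_\varepsilon$ is negligible.

By Lebesgue's differentiation theorem, so is
$$\omega_\varepsilon(x)=\varepsilon+\varepsilon^{-n}\int_{B_\varepsilon(x)}|\partial g(y)-\partial g(x)|\,dy.$$
Suppose $\varphi$ is Lipschitz, supported in $\overline B_\varepsilon(x)$, with $|D\varphi|\le C\varepsilon^{-n}$. Subtracting the constant $\partial g(x)$ inside $\mathcal D$ in (1) gives $|\langle\mathrm{Rm},\varphi\rangle|\le C\omega_\varepsilon(x)$. Apply this to $\varepsilon\rho_\varepsilon(x-\cdot)$ and to $(a-a(x))\rho_\varepsilon(x-\cdot)$, with $a$ Lipschitz. We obtain
$$\varepsilon|\mathrm{Rm}*\rho_\varepsilon|\le C\omega_\varepsilon,\qquad |(a\,\mathrm{Rm})*\rho_\varepsilon-a\,(\mathrm{Rm}*\rho_\varepsilon)|\le C\,\mathrm{Lip}(a)\,\omega_\varepsilon.\tag{4}$$

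Using a Lipschitz orthonormal frame, extend any $h$-unit $g$-null vector $w$ at $x$ to an $h$-unit null field $X$ with uniformly bounded Lipschitz constant. Taking $a=g^{-1}\otimes X\otimes X$ in (4) and using (2) gives
$$g^{ad}\,\mathrm{Rm}[g_\varepsilon]_{abcd}\,w^bw^c\ge-\kappa-(\text{negligible}),\tag{5}$$
uniformly in $w$.

Now put $g_k=\sum_\alpha\zeta_\alpha g^\alpha_\varepsilon$, where $(\zeta_\alpha)$ is a finite partition of unity and $g_\varepsilon^\alpha$ is the mollification in the $\alpha$-th chart. For (c), take $\zeta_1=1$ near $Q$. Since $\sum\zeta_\alpha=1$, derivatives of $\zeta_\alpha$ only multiply $g^\alpha_\varepsilon-g$ or its first derivatives. Hence
$$\Gamma_k-\sum\zeta_\alpha\Gamma[g_\varepsilon^\alpha]=O(\varepsilon),\qquad \mathrm{Rm}_k-\sum\zeta_\alpha\mathrm{Rm}[g_\varepsilon^\alpha]\ \text{ is negligible}.$$
This proves (a), (c), and (5) for $\mathrm{Rm}_k$.

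Every $h$-unit $g_k$-null vector is within $C\varepsilon$ of an $h$-unit $g$-null vector. Making this replacement in (5), and replacing $g^{-1}$ by $g_k^{-1}$, costs at most $C\varepsilon|\mathrm{Rm}_k|$. This is negligible by (4). So (b) holds with $e_k(x)$ the maximum of $(\mathrm{Ric}_k(w,w)+\kappa)_-$ over $h$-unit $g_k$-null vectors at $x$. ∎

By (a), $g_k$-geodesics in $O$ with unit initial $h$-speed and bounded $h$-length have speeds bounded above and below, and bounded accelerations. They therefore subconverge in $C^1$. The limit is a $g$-geodesic, by (a) and Mazur's lemma applied to the accelerations.

### The Riccati equation

Along a null geodesic $\gamma$ of a smooth metric, consider a symmetric solution $\chi$ of
$$\chi'+\chi^2+R(\cdot,\dot\gamma)\dot\gamma=0\tag{6}$$
on the $m$-dimensional screen bundle $\dot\gamma^\perp/\mathbb R\dot\gamma$. The null normal geodesics of a spacelike submanifold or a point provide such a solution between the initial point and the first focal point.

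Put $\theta=\operatorname{tr}\chi$. For affine $\psi$ with values in $[0,1]$, the trace of (6) gives $(\psi^2\theta)'\le m\psi'^2+\mathrm{Ric}(\dot\gamma,\dot\gamma)_-$. So if $\chi$ exists on $[a,b]$, then
$$\max\{-\theta(a),\theta(b)\}\le\frac m{b-a}+\int_a^b\mathrm{Ric}(\dot\gamma,\dot\gamma)_-\,d\lambda.\tag{7}$$

### Reduction to null curves

Let $\hat M=M\times\mathbb R$ and $\hat g=g+dz^2$. The *lift* of a causal curve $\eta$ is the null curve $\hat\eta=(\eta,z)$ with $\dot z=\sqrt{-g(\dot\eta,\dot\eta)}$.

**Lemma 2.** If (2) holds with $\kappa\ge0$ for smooth timelike fields, it holds for Lipschitz null fields on both $M$ and $\hat M$. The lift of a maximizer is a null maximizer. Null geodesics of $\hat M$ project to causal geodesics of $M$.

*Proof.* A future causal Lipschitz field $X$ is locally approximated by the smooth timelike fields $X*\rho_\varepsilon+\sqrt\varepsilon Z$. These converge uniformly, and their derivatives converge boundedly almost everywhere. So (2) holds for $X$. On each slice $z=\mathrm{const}$, a Lipschitz null field of $\hat M$ projects to a Lipschitz causal field. Since $\widehat{\mathrm{Ric}}$ is the pullback of $\mathrm{Ric}$, integration in $z$ proves the first assertion.

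A timelike curve in $\hat M$ projects to a curve of length greater than $|\Delta z|$. This proves the second assertion. The third holds because the connection is a product, so $z$ is affine along geodesics. ∎

## 3. Maximizers do not branch

Assume the hypothesis of Theorem A(a). Take coordinates $(t,x)\in\mathbb R\times\mathbb R^d$, $d=n-1$, centred at a point where $g$ equals the Minkowski metric.

With a cutoff, extend $g$ and the $g_k$ from a small ball $U$ to metrics on $\mathbb R^n$ that are uniformly close to the Minkowski metric. These are globally hyperbolic, and the spatial block $(g^{ij})$ of the inverse metric is uniformly positive definite. Choose a smaller ball $U'$ about $0$ such that causal curves with endpoints in $U'$ stay in $U$. In this section, causal relations refer to the extended metrics.

For a nonempty finite set $A$ we have $I^-(A)=\{t<f(x)\}$ and $I_k^-(A)=\{t<f_k(x)\}$, with $f$ and $f_k$ $2$-Lipschitz. By (C1), $\liminf f_k\ge f$. By (C2), $\limsup f_k\le f$. Thus $f_k\to f$ locally uniformly.

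**Lemma 3.** If $A\subset U'\setminus\{0\}$ is finite and $f(0)=0$, then
$$\partial_i\big(g^{ij}(f(x),x)\,\partial_jf\big)\ge-C$$
in distributions near $0$.

*Proof.* Take $x$ in a small fixed ball and $k$ large. The point $y=(f_k(x),x)$ lies in $U'$, at a definite distance from $A$. It is joined to $A$ by an achronal $g_k$-null geodesic $\gamma:[0,2b]\to U$ with unit initial speed. The number $b$ lies between two positive constants.

No point of $\gamma([0,b))$ is conjugate to $\gamma(b)$. So the corresponding sheet of the past light cone of $\gamma(b)$ is, near $y$, the graph of a smooth function $\phi\le f_k$ with $\phi(x)=f_k(x)$.

Put $\psi=\phi(x)-t$ and $L=\nabla^{g_k}\psi$. At $y$, $L$ is a positive multiple of $\dot\gamma(0)$, of length comparable to $1$. By (7) and Lemma 1(b), the expansion of the cone satisfies $\theta_L\ge-C$ at $y$, with $C$ independent of $x$ and $k$.

Choose a null vector $N$ at $y$, of bounded length, with $g_k(L,N)=-1$. Then
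$$\Box_k\psi=\theta_L-2\,\mathrm{Hess}\,\psi(L,N)=\theta_L-N\big(g_k(L,L)\big).$$
The function $g_k(L,L)=g_k^{ab}\psi_a\psi_b$ vanishes on the graph. Its $t$-derivative at $y$ is bounded, because $d\psi$ does not depend on $t$. So its whole differential at $y$ is bounded. Since $\Box_k\psi=g_k^{ij}\phi_{ij}+O(1)$, we obtain
$$g_k^{ij}(y)\,\phi_{ij}(x)\ge-C.\tag{8}$$

For fixed $k$, the geodesics used here lie in a compact family of achronal segments. The Hessians $D^2\phi(x)$ are therefore bounded, and $f_k$ is semiconvex (compare [CDGH]). So $D^2f_k$ is a measure with nonnegative singular part. By Alexandrov's theorem, its absolutely continuous part is at least $D^2\phi(x)$ at almost every $x$.

The coefficients $g_k^{ij}(f_k(x),x)$ are uniformly Lipschitz, so (8) gives $\partial_i(g_k^{ij}(f_k,x)\partial_jf_k)\ge-C$. These coefficients converge uniformly and $Df_k\to Df$ weakly-$*$. The inequality passes to the limit. ∎

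**Lemma 4.** Let $a(t,x)$ be a Lipschitz, symmetric, uniformly positive definite matrix. Let $u\le v$ be Lipschitz functions near $0\in\mathbb R^d$ with
$$\operatorname{div}(a(u,x)Du)\ge-C,\qquad\operatorname{div}(a(v,x)Dv)\le C.$$
Then, for points $x,x'$ near $0$ at which $u=v$ and $u$ is differentiable,
$$|Du(x)-Du(x')|\le C'|x-x'|\log\frac1{|x-x'|}.$$

*Proof.* We use harmonic replacement on dyadic scales, in the manner of Campanato. Fix such a point. After a translation and a linear change of variables of bounded distortion, we may assume that it is $0$, that $u(0)=v(0)=0$, and that $a(0,0)=I$. All constants below, and a small radius $r_0$, are independent of the point.

The matrices $a(u(y),y)-I$ and $a(v(y),y)-I$ are $O(|y|)$, and $1=\operatorname{div}(y/d)$. Hence
$$\Delta u\ge\operatorname{div}G_1,\qquad\Delta v\le\operatorname{div}G_2,\qquad|G_i(y)|\le C|y|.$$
For $r\le r_0$, let $H_r$ be the harmonic function on $B_r$ with boundary values $u$. The rescaled weak maximum principle [GT, Theorem 8.16] gives
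$$u\le H_r+Cr^2,\qquad v\ge H_r-Cr^2\qquad\text{on }B_r.\tag{9}$$
Evaluating at $0$ gives $|H_r(0)|\le Cr^2$.

By (9), the harmonic function $H_r-H_{r/2}+Cr^2$ is nonnegative on $\partial B_{r/2}$, hence on $B_{r/2}$. Its value at $0$ is $O(r^2)$. Harnack's inequality and interior estimates give
$$|D^j(H_r-H_{r/2})|\le Cr^{2-j}\quad\text{on }B_{r/4},\qquad j=1,2.$$
Sum over the radii $2^{-i}r_0$. We obtain a vector $\beta$ such that, for each of these radii $r$,
$$|DH_r(0)-\beta|\le Cr,\qquad\sup_{B_{r/2}}|D^2H_r|\le C\log(1/r).$$

With (9), this gives $u(y)-\beta\cdot y\le Cr^2\log(1/r)$ on $B_r$ for all small $r$. On the other hand, the mean of $u(y)-\beta\cdot y$ over each sphere $\partial B_s$ is $H_s(0)\ge-Cs^2$. Together these bounds yield
$$r^{-d}\int_{B_r}|u(y)-\beta\cdot y|\,dy\le Cr^2\log(1/r).\tag{10}$$
In particular, $\beta=Du(0)$.

Return to the original coordinates and apply (10) at $x$ and $x'$, with $r=2|x-x'|$. On $B_{r/2}(x)$, the two affine Taylor polynomials of $u$ have mean absolute difference at most $Cr^2\log(1/r)$. Their gradients therefore differ by at most $Cr\log(1/r)$. ∎

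**Proof of Theorem A.** By Lemma 2, (b) follows from (a) applied to $\hat M$. For (a), by connectedness and time duality, it suffices to show that null maximizers $\eta_1,\eta_2$ that agree on $[-\epsilon,0]$ agree slightly beyond $0$.

Use the coordinates above at $\eta_1(0)$, with $\epsilon$ small. Write
$$I^-(\{\eta_1(\epsilon),\eta_2(\epsilon)\})=\{t<u(x)\},\qquad I^+(\eta_1(-\epsilon))=\{t>v(x)\}.$$
These sets are disjoint by achronality, so $u\le v$. Both curves lie in the closures of both sets, hence in $\{t=u(x)=v(x)\}$. By Lemma 3 and its time dual, Lemma 4 applies.

Let $y=(u(x),x)=\eta_i(r)$ with $|r|<\epsilon$, and let $w=\dot\eta_i(r)$. If $g(w,X)>0$, then $cw-X$ is future timelike for large $c$. So for small $s>0$ we have $y+sX\ll\eta_i(r+cs)$, and therefore $y+sX\in\{t<u\}$. Dually, $g(w,X)<0$ implies $y+sX\in\{t>v\}\subset\{t>u\}$.

Thus all directional derivatives of $u$ exist at $x$, and they are given by the linear function with graph $w^\perp$. Since $u$ is Lipschitz, it is differentiable at $x$. Moreover, $w$ is the $h$-normalization of $g_y^{-1}(du-dt)$, which is a Lipschitz function of $(y,Du(x))$.

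Lemma 4 now shows that $\delta(r)=|\eta_1(r)-\eta_2(r)|$ satisfies $\delta'\le C\delta\log(1/\delta)$ almost everywhere near $0$. Since $\delta(0)=0$, Osgood's lemma gives $\delta=0$ near $0$. ∎

Osgood's lemma was used to exclude branching under two-sided Riemannian Ricci bounds in [AKKLT, §2.5]. In our situation the connection may be discontinuous, and the log-Lipschitz estimate is needed only on the contact set.

## 4. Approximating a null maximizer

From now on we assume the NEC. Write $S_s=\Phi_s(S)$. Every vector is regarded as normal to a point.

The use of non-branching to approximate a given maximizer comes from [KOSS]. Step 4 below is a null analogue of the segment inequalities of [CC, GKOS].

**Proposition 5.** Let $S$ be a point or a smooth spacelike submanifold of codimension two. Let $\ell>0$, and let $\eta:[0,\ell+1]\to O$ be a future causal curve that starts on $S$ and avoids $I^+(S)$. Let $g_k$ be as in Lemma 1, and let $e_k\ge0$ be any negligible sequence of continuous functions on $O$.

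Then, along a subsequence, there are $s_k\to0$ and $g_k$-null geodesics $\gamma_k:[0,b_k]\to O$ with unit initial $h$-speed such that:

(i) $\gamma_k$ starts normally to $S_{s_k}$ and has no focal point before $b_k$;

(ii) $\gamma_k$ converges in $C^1$ to a geodesic parametrization of $\eta|_{[0,\ell]}$;

(iii) $\int_0^{b_k}e_k(\gamma_k(\lambda))\,d\lambda\to0$.

*Proof.* By push-up, $\eta$ is achronal. Put $p=\eta(0)$, $q=\eta(\ell)$ and $g_\infty=g$.

**Step 1: we may assume that $\eta$ is injective.** Otherwise $\eta$ contains a simple loop. The periodic extension of this loop is an achronal causal curve. It is therefore $C^1$, and it coincides with $\eta$ by Theorem A. So the image of $\eta$ is an embedded circle.

Pass to the universal cover of a neighbourhood that retracts onto this circle. Lift $\eta$, the metrics, $e_k$, $Z$ and a small piece of $S$. The lifted curve is injective and the hypotheses persist. The rest of the proof takes place in a compact neighbourhood of the curve, and its conclusions descend to $M$.

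**Step 2: localization.** Choose a thin open neighbourhood $W\Subset O$ of $\eta$ such that $\overline W$ contains no future-inextendible causal curve. This is possible: otherwise (C2) gives such a curve inside the embedded arc $\eta$, along which it would have to move monotonically. In particular, $\overline W$ contains no closed causal curve. By (C2), the $g_k$-causal curves in $\overline W$ have uniformly bounded $h$-length for large $k\le\infty$.

Shrink $S$ to a small compact disc about $p$, unless it is a point. We can then arrange the following.

**(A)** For small $|s|$ and large $k\le\infty$, no nonconstant $g_k$-causal curve in $\overline W$ has both endpoints on $S_s$.

Indeed, suppose there were counterexamples with the discs shrinking to $p$, $s\to0$ and $k\to\infty$. They cannot shrink to a point, because short chords of $S_s$ are uniformly spacelike. So they subconverge to a closed causal curve in $\overline W$, which is impossible.

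**(U)** The only $g$-causal curve in $\overline W$ from $S$ to $q$ is $\eta|_{[0,\ell]}$.

Indeed, any such curve followed by $\eta|_{[\ell,\ell+1]}$ avoids $I^+(S)$, so it is achronal. By Theorem A, one of the two curves from $S$ to $q$ is a final segment of the other. By (A), they are equal.

**Step 3: optimal geodesics reach an open set.** Fix a small $\sigma>0$. Let $u_k(x)$ be the largest $s\in[-\sigma,\sigma]$ such that a $g_k$-causal curve in $\overline W$ runs from $S_s$ to $x$. Put $u_k(x)=-\infty$ if there is none. By (C2), the maximum is attained and $u_k$ is upper semicontinuous.

There is an open ball $\Omega\subset B_\sigma(q)$ about $q$, independent of $k$, such that $-\sigma<u_k<\sigma$ on $\Omega$ for large $k$. For the lower bound, join $\Phi_{-\sigma}(p)$ to $q$ by a piecewise $C^1$ timelike curve in $W$. Small perturbations of this curve are $g_k$-timelike for large $k$. If the upper bound failed on every ball, (C2) would give $q\in J^+(S_\sigma)\subset I^+(S)$.

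Call a nonconstant $g_k$-causal curve in $W$ *optimal* if it runs from a non-boundary point of $S_s$, with $|s|<\sigma$, to a point $x$ with $u_k(x)=s$. By (U) and (C2), for small $\sigma$ and large $k$, the curves realizing $u_k$ on $\Omega$ avoid $\partial W$ and do not start on $\partial S_s$. So every point of $\Omega$ is the endpoint of an optimal curve.

The endpoint of an optimal curve cannot be reached from $S_s$ by a $g_k$-timelike curve in $W$, since $s$ could then be increased. Optimal curves are therefore null geodesics normal to $S_s$, with no focal point before their endpoint [O, Theorem 10.51]. Their initial segments are again optimal.

Suppose two optimal curves pass through a point $y$ that is interior to both. Both have $s=u_k(y)$. Switching from one to the other at $y$ gives an optimal curve, so their directions at $y$ agree. By (A), they also have the same initial point.

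**Step 4: a null segment inequality.** Let $\Xi$ be the $(n-1)$-manifold of pairs $\xi=(s,\nu)$, where $|s|<\sigma$ and $\nu$ is an $h$-unit future $g_k$-null normal at a non-boundary point of $S_s$. Give $\Xi$ any smooth positive measure. Put
$$\Psi(\xi,\lambda)=\gamma_\xi(\lambda)=\exp^{g_k}(\lambda\nu),\qquad\mathcal G=\{(\xi,\lambda):\lambda>0,\ \gamma_\xi|_{[0,\lambda]}\text{ is optimal}\}.$$
The set $\mathcal G$ is Borel. Its nonempty fibres are intervals from $0$ to some $c(\xi)\le\Lambda$, with $\Lambda$ independent of $k$. By Step 3, $\Psi(\mathcal G)\supset\Omega$, and $\Psi$ is injective on $\mathcal G$ outside the null set $\{\lambda=c(\xi)\}$.

Let $\mathcal J$ be the Jacobian of $\Psi$ with respect to $\mathrm{vol}_{g_k}$. Each Jacobi field $J$ obtained by varying $\xi$ has $g_k(J,\dot\gamma_\xi)$ constant in $\lambda$, because the variation is through null geodesics. This constant is $0$ for the $m$ directions that fix $s$. For a direction that changes $s$ at unit rate, it is $g_k(Z,\nu)\neq0$.

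Computing in a parallel null frame, $\mathcal J$ is therefore the determinant of the first $m$ fields in the screen bundle, times a factor independent of $\lambda$. By (7) and Lemma 1(b),
$$\partial_\lambda\log\mathcal J=\theta\le m/\lambda+C.$$
Hence $\mathcal J(\xi,\lambda')\le C_\sigma\mathcal J(\xi,\lambda)$ for $\sigma\le\lambda\le\lambda'<c(\xi)$, with $C_\sigma$ independent of $k$.

Set $I(\xi,\lambda')=\int_\sigma^{\lambda'}e_k(\gamma_\xi(\lambda))\,d\lambda$ for $\lambda'\ge\sigma$, and $I=0$ otherwise. Fubini's theorem and the area formula give
$$\int_{\mathcal G}I\,\mathcal J\le C_\sigma\Lambda\int_{\mathcal G}(e_k\circ\Psi)\,\mathcal J\le C_\sigma\Lambda\int_We_k\,d\mathrm{vol}_{g_k}\longrightarrow0.$$
On the other hand, $\int_{\mathcal G\cap\Psi^{-1}(\Omega)}\mathcal J=\mathrm{vol}_{g_k}(\Omega)$ is bounded away from zero. So for large $k$, some optimal geodesic ending in $\Omega$ has $I\le\sigma$. Since the $e_k$ are uniformly bounded, the integral of $e_k$ along this entire geodesic is at most $C\sigma$, with $C$ independent of $\sigma$ and $k$.

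**Step 5: passage to the limit.** Let $\sigma\to0$, choosing $k$ large for each $\sigma$. This gives (i) and (iii). A subsequence converges in $C^1$ to a causal $g$-geodesic in $\overline W$ from $S$ to $q$. Now (U) gives (ii). ∎

## 5. Focusing and Penrose's theorem

**Proposition 6.** Let $S$ be a spacelike $C^2$ submanifold of codimension two. Let $\eta$ be a future-inextendible causal curve that starts on $S$ and avoids $I^+(S)$. Then $\nu=\dot\eta(0)$ is a null normal to $S$. If $\theta_S^+(\nu)\le-\theta_0<0$, then $\eta$ has a geodesic parametrization on $[0,b)$ with initial velocity $\nu$ and $b\le m/\theta_0$.

*Proof.* Suppose first that $S$ is smooth. Fix $\ell$, and apply Proposition 5 with the functions $e_k$ of Lemma 1(b), for $\kappa=0$. Normality follows from (i) and (ii).

By Lemma 1(a), the initial expansions satisfy $\limsup\theta_k(0)\le\theta_S^+(\nu)$. By (7), (i) and (iii),
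$$-\theta_k(0)\le m/b_k+o(1).$$
So $\eta|_{[0,\ell]}$ has a geodesic parametrization with initial velocity $\nu$ and parameter length at most $m/\theta_0$. Let $\ell\to\infty$ and use (C4).

If $S$ is only $C^2$, parametrize it in a chart by $F(y)$, with $F(0)=\eta(0)$. Replace $F$ by its second-order Taylor polynomial plus $\delta|y|^2Z(\eta(0))$. Near $y=0$ this defines a smooth surface in $J^+(S)$. It has the same tangent space at $\eta(0)$, and $\theta^+$ changes there by $O(\delta)$. Apply the argument to these surfaces, with $\delta\to0$ as $\ell\to\infty$. ∎

**Proposition 7.** If $\eta$ is a generic null line, one of its two halves can be parametrized as an incomplete ray.

*Proof.* Suppose not, and let (3) hold at $p=\eta(0)$. Fix a small compact coordinate ball $Q$ about $p$, and a compact neighbourhood $\mathcal N$ of $(\dot\eta(0),V_0)$, such that (3) holds near $Q$ for all pairs in $\mathcal N$.

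Let $T>2$. By (C4), there is $\ell$ such that every geodesic parametrization of $\eta|_{[-\ell,\ell]}$ with unit speed at $\eta(0)$ has parameter length greater than $T$ on both sides.

Apply Lemma 1, including (c), on a neighbourhood of $Q\cup\eta([-\ell,\ell+1])$. By (3), the continuous functions
$$\max_{(X,V)\in\mathcal N}\big(\pm\mathrm{Rm}_k(V,X,X,V)-c\big)_-$$
are negligible on $Q$. Multiply them by a fixed cutoff, supported in $Q$ and equal to $1$ on a smaller ball $Q'$ about $p$. Add the result to the functions of Lemma 1(b), and call the sum $e_k$.

Apply Proposition 5 with $S=\{\eta(-\ell)\}$. After an affine change of parameter, we obtain $g_k$-null geodesics $\gamma_k$ on $[-T,T]$ with
$$\dot\gamma_k(0)\to\dot\eta(0),\qquad\int_{-T}^Te_k(\gamma_k)\,d\lambda\to0.$$
Each carries a solution $\chi_k$ of (6) on $[-T,T]$.

Choose parallel fields $V_k\perp\dot\gamma_k$ with $V_k(0)\to V_0$. The bound for $\Gamma_k$ on $Q$ is independent of $T$. So there is $\delta\in(0,1)$, independent of $T$, such that $\gamma_k\in Q'$ and $(\dot\gamma_k,V_k)\in\mathcal N$ on $[-\delta,\delta]$ for large $k$.

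Integrate the trace of (6) over $[-\delta,\delta]$, and use (7) on $[-T,-\delta]$ and $[\delta,T]$. This gives
$$\|\chi_k\|^2:=\int_{-\delta}^\delta|\chi_k|^2\,d\lambda\le\theta_k(-\delta)-\theta_k(\delta)+o(1)\le\frac{2m}{T-1}+o(1).$$

Fix $\zeta\in C_c^\infty(-\delta,\delta)$ with $\zeta\ge0$ and $\int\zeta=1$. Evaluate (6) on $(V_k,V_k)$, multiply by $\zeta$ and integrate by parts. We obtain
$$c-o(1)\le\Big|\int\zeta\,\mathrm{Rm}_k(V_k,\dot\gamma_k,\dot\gamma_k,V_k)\,d\lambda\Big|\le C\big(\|\chi_k\|+\|\chi_k\|^2\big),$$
with $C$ independent of $T$. Letting $k\to\infty$ and then $T\to\infty$ contradicts $c>0$. ∎

Write $E^\pm(A)=J^\pm(A)\setminus I^\pm(A)$.

**Lemma 8.** Let $A$ be compact. If no future-inextendible causal curve from $A$ avoids $I^+(A)$, then $E^+(A)$ is compact.

*Proof.* By push-up, $E^+(A)$ is the set of endpoints of the causal curves from $A$ that avoid $I^+(A)$, including constant curves. By (C2), these curves have bounded $h$-length and form a compact family. ∎

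**Proof of Theorem B.** By Proposition 6 and Lemma 8, it suffices to show that $E^+(S)$ is not compact. This is Penrose's topological argument.

The spacetime is globally hyperbolic, so $J^+(S)$ is closed [S]. Hence $E^+(S)=\partial I^+(S)$ is an achronal topological hypersurface. It is nonempty, since $S\subset I^+(S)$ would, by compactness, produce a closed timelike curve.

Projection along $Z$ maps $E^+(S)$ continuously and injectively into the connected Cauchy hypersurface. The image is open by invariance of domain. If $E^+(S)$ were compact, the image would also be closed, and the Cauchy hypersurface would be compact. ∎

## 6. The Hawking–Penrose theorem

The next proposition is the causal argument of [HP] and needs no energy condition. We include a proof to show that it uses only (C1) and (C2).

**Proposition 9.** If $M$ has no closed timelike curves and no lines, then $E^+(A)$ is noncompact for every nonempty compact set $A$.

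*Proof.* **Step 0: $M$ is strongly causal.** Otherwise there are causal curves $c_j:[0,L_j]\to M$ with both endpoints tending to a point $p$ and $\inf L_j>0$.

If $L_j$ has a bounded subsequence, we get a closed causal curve. It is achronal, so its periodic extension is a line. If $L_j\to\infty$, the two ends converge to a future-inextendible curve from $p$ and a past-inextendible curve to $p$. No point of the second chronologically precedes a point of the first, since $c_j$ would then yield a closed timelike curve. Their union is thus a line. Both cases are excluded.

In particular, inextendible causal curves eventually leave every compact set.

Now suppose that $E=E^+(A)$ is compact. Put $Y=\overline{I^+(A)}$. Then $J^+(Y)\subset Y$ and $\partial Y=Y\setminus I^+(A)$.

Let $F$ be the set of points from which some past-inextendible causal curve stays in $Y$, and put $D=Y\setminus F$. By (C2), $F$ is closed, and clearly $J^+(F)\subset F$. For fixed $x\in D$, the past causal curves from $x$ in $Y$ stay in $D$ and have bounded $h$-length.

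Approximating a point of $D\cap\partial Y$ by points of $I^+(A)$, and applying (C2) to past timelike curves from these points to $A$, gives
$$D\cap\partial Y\subset E.\tag{11}$$

**Step 1: some forward $Z$-orbit $\alpha$ from $E$ stays in $D$.** Suppose not. Then every such orbit enters the open set $I^+(F)\subset F$, and by compactness it does so within a uniform time $s_0$.

The backward orbit of a point of $D$ leaves $Y$, and by (11) it leaves through $E$. Hence $D\subset\Phi([0,s_0]\times E)$, and $K=A\cup\overline D$ is compact. Since $Y$ is noncompact, $F\ne\emptyset$.

Let $x\in I^+(F)$. Following a past-inextendible curve in $F$, we find $y\in I^+(F)$ with $y\ll x$ and $d_h(y,K)>1$. A past timelike curve from $y$ to $A$ has its last point of $F$ in $K$. Just before that point, it contains points of $I^+(F)$ arbitrarily close to $K$.

Iterating gives $x_1\gg y_1\gg x_2\gg y_2\gg\cdots$ with $d_h(x_j,K)\to0$ and $d_h(y_j,K)>1$. This contradicts strong causality.

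**Step 2: a set with compact $E^-$.** Put $P=I^-(\alpha)$ and $A'=E\cap\overline P$. The set $A'$ is compact and contains $\alpha(0)$.

A future timelike curve from a point of $P\setminus I^+(A)$ to $\alpha$ first meets $Y$ in $D\cap\partial Y$. So by (11),
$$P\setminus I^+(A)\subset A'\cup I^-(A').\tag{12}$$

Suppose a past-inextendible causal curve $\beta$ from $A'$ avoids $I^-(A')$. It lies in $\overline P\setminus I^+(A)$. If it entered $P$, it would stay in $P$, and hence in the compact set $A'$ by (12). This is impossible, so $\beta\subset\partial P$.

Every point of $\partial P$ starts a future-inextendible causal curve in $\partial P$. To see this, take a limit of curves that run from nearby points of $P$ to $\alpha$ and then follow $\alpha$. Joining such a curve to $\beta$ gives a line, because $\partial P$ is achronal.

So no such $\beta$ exists. By the time dual of Lemma 8, $E^-(A')$ is compact.

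**Step 3: construction of a line.** Define $Y'=\overline{I^-(A')}$ and $D'\subset Y'$ dually to $Y$ and $D$. The dual of Step 1 gives a backward $Z$-orbit from $E^-(A')$ that stays in $D'$. Choose points $a_j$ on it that leave every compact set. Since $a_j\in I^-(A')\subset P$, there are points $b_j\in\alpha\cap I^+(A)$, also leaving every compact set, with $a_j\ll b_j$.

By (12), a causal curve from $a_j$ to $b_j$ lies in $Y'\cup Y$. Its part in $Y'$ is an initial segment, and its part in $Y$ is a final segment. Since $a_j\in D'$ and $b_j\in D$, these curves have bounded $h$-length for fixed $j$. By (C2), one of them is a maximizer.

Since $Y'\cap I^+(A)=\emptyset$, this maximizer leaves $Y'$. By the dual of (11), it leaves through the compact set $E^-(A')$. Centred there, the maximizers subconverge to a causal curve that is inextendible in both directions. Upper semicontinuity of length and lower semicontinuity of $\tau$ make it a line, a contradiction. ∎

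**Proof of Theorem C.** Suppose there is no incomplete ray. By Lemma 2, both $M$ and $\hat M$ satisfy the NEC.

A line in $M$ would lift to a null line in $\hat M$. The lift is generic, using the product chart and the vector $(V_0,0)$. By Proposition 7, one half of it is an incomplete ray, and this projects to an incomplete ray in $M$. So $M$ has no lines.

Let $A$ be the compact set given in hypothesis 1, 2 or 3. We show that $E^+(A)$ is compact, contradicting Proposition 9.

In case 1, $A$ is closed in $\partial I^+(A)$, and it is open there by invariance of domain. A causal curve from $A$ that avoids $I^+(A)$ lies in $\partial I^+(A)$, and hence stays in $A$. Thus $E^+(A)=A$.

In cases 2 and 3, suppose a future-inextendible causal curve from $A$ avoids $I^+(A)$. It is a null maximizer. In case 2, Proposition 6 makes it an incomplete ray. In case 3, Proposition 6 applies to its tail starting on $S$, because $I^+(S)\subset I^+(p)$. So no such curve exists, and $E^+(A)$ is compact by Lemma 8. ∎
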